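\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\title{From long range ferromagnets to the Rosenblatt process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Rosenblatt process is the scaling limit of the magnetization of the classical XY chain with couplings $|x-y|^{-1-\alpha}$, $1/2<\alpha<1$, at every temperature at which the spontaneous magnetization is positive. More generally, for the XY and Heisenberg models on $\Z^d$ with couplings $|x-y|^{-d-\alpha}$, $d/2<\alpha<\min(d,2)$, the transverse spin components converge to Gaussian fields, and the longitudinal component converges to a multiple of the sum of their Wick squares. Bleher and Major found this behavior in hierarchical models at low temperature. Our proof combines the Lee--Yang theorem with stochastic localization and needs no small parameter.

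\medskip\noindent
{\bf Keywords:} Rosenblatt process, Wick square, XY model, Heisenberg model, Lee--Yang theorem.

\noindent
{\bf MSC:} Primary 60G18, 82B20. Secondary 60F17, 60K35.
\end{abstract}

\section{Introduction}

The Rosenblatt process is the non Gaussian self-similar process that arises from quadratic functions of long range dependent Gaussian sequences \cite{T,DM}. It is the Wick square of a Gaussian random distribution, tested against indicator functions \cite{D,BGT}. Bojdecki, Gorostiza and Talarczyk \cite{BGT} sought a physical model of this process, and derived it from the intersection local times of a Poisson system of charged stable particles. Treszczotko \cite{Tr} extended their construction to all Hermite processes. In these models the particles do not interact, and the nonlinearity is built into the observed functional. One may ask whether the process also describes a plain sum of spins in an interacting system in equilibrium.

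Statistical mechanics suggests where to look. In a ferromagnet with a broken continuous symmetry, the local magnetization should turn easily but keep its length. Its fluctuations along the mean direction should then be quadratic in its fluctuations across that direction. This is the prediction of Patashinskii and Pokrovskii \cite{PP}. Bleher and Major \cite{BM} proved the corresponding non Gaussian limit theorem for Dyson's hierarchical vector model at low temperature, and expected translation invariant models to behave in the same way. For such models, correlation inequalities bound the longitudinal correlation of the XY model from below by a multiple of the square of the transverse one \cite{DN}. For nearest neighbor interactions in $d\ge3$ there are low temperature expansions \cite{BFLLS,GO} and results on the asymptotics of correlations at low temperature \cite{BO,DW}. None of these works identifies the limit law of the longitudinal component.

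The aim of this paper is to prove the prediction for translation invariant long range models, in the whole ordered phase. The results are as follows.

Consider unit vectors $S_x\in\R^N$, $x\in\Z^d$, with $N=2$ (XY model) or $N=3$ (Heisenberg model), and couplings $|x-y|^{-d-\alpha}$, $0<\alpha<\min(d,2)$. Take any temperature at which the spontaneous magnetization $m$ is positive, and a state magnetized along the first axis. The rescaled transverse components converge to independent Gaussian fields $X^2,\dots,X^N$ with an explicit covariance $\gamma|x-y|^{\alpha-d}$ (Proposition \ref{p:trans}). The main result (Theorem \ref{t:main}) is that for $\alpha>d/2$, jointly with this convergence,
\begin{equation}\label{e:intro}
n^{-\alpha}\sum_x\varphi(x/n)\,(S^1_x-m)\ \Rightarrow\ -\frac1{2m}\sum_{k=2}^N\pr{\wick{(X^k)^2}}{\varphi}.
\end{equation}
This is the entire range in which the Wick square exists: $1/2<\alpha<1$ for $d=1$, $1<\alpha<2$ for $d=2$, and $3/2<\alpha<2$ for $d=3$. For the XY chain, the partial sums of $S^1_x-m$ converge in the functional sense to a negative multiple of the Rosenblatt process with parameter $H=\alpha$ (Theorem \ref{t:ros}). Thus every $H\in(1/2,1)$ occurs.

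A second result gives, for $d=1$, the exact asymptotics of the transverse and longitudinal correlations (Theorem \ref{t:corr}).

The main difficulty is to show that the length of the local magnetization has no large fluctuations of its own. We observe block averages of the spins through Gaussian noise, from large blocks to small ones. This is a form of Eldan's stochastic localization \cite{E}, which is closely related to the Polchinski flow \cite{BBD}. Conditioning on the observations removes part of the long range interaction and replaces it by an external field, which nearly points along the first axis. The Lee--Yang theorem applies to the conditioned system and gives bounds that are uniform over the scales. We then identify the limit by integration by parts. The use of Lee--Yang analyticity to bound correlations is classical (see \cite{FR}), and the combination of infrared bounds with integration by parts goes back to \cite{BFLLS}.

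Section 2 recalls the limit objects, the model, and two classical theorems. Section 3 describes the observation scheme and states the limit theorems. Section 4 concerns the decay of correlations, and Section 5 lists some open questions. All proofs are collected in Section 6.

We use the following notation:\\
$e=(1,0,\dots,0)\in\R^N$,\\
$|\cdot|$: the Euclidean norm of a real or complex vector, or the cardinality of a set,\\
$\|\cdot\|_p$: the $L^p$ norm of a random variable,\\
$\widehat\varphi$: the Fourier transform of $\varphi$,\\
$\Rightarrow$: convergence in law,\\
$C,c$: positive constants depending on $d,N,\alpha,\beta$, with further dependencies in parentheses,\\
$A\asymp B$: $cB\le A\le CB$.

\section{Background}

\subsection{The Wick square and the Rosenblatt process}

Throughout, $d\ge1$, $0<\alpha<\min(d,2)$ and $\beta>0$. For $g\in C_c^\infty(\R^d)$ let
\[
\LL g(x)=\text{p.v.}\int\frac{g(x)-g(y)}{|x-y|^{d+\alpha}}\,dy .
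\]
This operator has Fourier multiplier $c_\alpha|\xi|^\alpha$ with $c_\alpha>0$. The function
\begin{equation}\label{e:G}
G(x)=\gamma|x|^{\alpha-d},\qquad
\gamma=\frac{\alpha\sin(\pi\alpha/2)}{2\pi^{d+1}\beta}\,\Gamma\Big(\frac{d-\alpha}2\Big)\Gamma\Big(\frac{d+\alpha}2\Big),
\end{equation}
has Fourier transform $(\beta c_\alpha|\xi|^\alpha)^{-1}$, so $G*\LL g=g/\beta$.

Let $\T$ be the space of bounded, almost everywhere continuous functions on $\R^d$ that are $O(|x|^{-d-\alpha})$ at infinity. It contains every $\LL g$. Let $\T_c$ be the subspace of functions with compact support. We denote by $X$ the centered Gaussian field with
\[
E\pr X{\psi_1}\pr X{\psi_2}=\int\psi_1\,(G*\psi_2),\qquad\psi_1,\psi_2\in\T,
\]
and we put $\|\psi\|_*=\|\pr X\psi\|_2$.

If $\alpha>d/2$, then $G$ is locally square integrable and the Wick square of $X$ exists. For $\varphi\in\T_c$, $\pr{\wick{X^2}}\varphi$ is the element of the second Wiener chaos of $X$ determined by
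\begin{equation}\label{e:wick}
E\pr{\wick{X^2}}\varphi\pr X{\psi_1}\pr X{\psi_2}=2\int\varphi\,(G*\psi_1)(G*\psi_2).
\end{equation}
Its variance is $2\iint\varphi(x)\varphi(y)G(x-y)^2dxdy$. For $d=1$ and $1/2<\alpha<1$,
\begin{equation}\label{e:pair}
\pr X{\one_{[0,t]}}=\Big(\frac{2\gamma}{\alpha(1+\alpha)}\Big)^{1/2}B_t,\qquad
\pr{\wick{X^2}}{\one_{[0,t]}}=\Big(\frac{2\gamma^2}{\alpha(2\alpha-1)}\Big)^{1/2}\xi_t,
\end{equation}
where $B$ is a fractional Brownian motion with parameter $(1+\alpha)/2$, $\xi$ is the Rosenblatt process with parameter $\alpha$, and both have variance $1$ at time $1$ (\cite{D}; \cite[Theorem 3.2]{BGT}).

\subsection{The spin system}

Put $J(x)=|x|^{-d-\alpha}$ for $x\in\Z^d\setminus\{0\}$, and $J(0)=0$. On the torus $(\Z/2K\Z)^d$ let $J_K(x)=\sum_zJ(x+2Kz)$. For $h\ge0$, let $\mu_{K,h}$ be the probability measure with density proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}}J_K(x-y)\,S_x\cdot S_y+h\sum_xS^1_x\Big)
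\]
with respect to the product of the uniform measures on the unit sphere of $\R^N$. The pressure $p(h)$ is the limit of the logarithm of the normalizing constant divided by the volume. It is convex, and free boundary conditions give the same limit. The spontaneous magnetization is $m=p'(0+)$.

We fix any weak limit $\mu$ of $\mu_{K,h}$ as $K\to\infty$ and then $h\downarrow0$, along subsequences. It is a translation invariant Gibbs measure in zero field. For each $k\ge2$ it is invariant under the reflection $S^k\mapsto-S^k$. We write
\[
u_x=S_x-me,\qquad u^j(a)=\sum_xa(x)u^j_x .
\]
\emph{From now on we assume only that $N\in\{2,3\}$ and $m>0$.}

\subsection{The Lee--Yang theorem and Gaussian domination}

We use the following form of the Lee--Yang theorem (\cite{SF,Du,LS}; see also \cite{FR}).

\begin{prop}\label{p:LY}
Let $N\in\{2,3\}$, and consider finitely many spins with couplings $J'_{xy}\ge0$ and fields $h_x\in\C^N$. If $\re h_x^1>\sum_{k\ge2}|h_x^k|$ for all $x$, then
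\[
\int\exp\Big(\sum_{\{x,y\}}J'_{xy}S_x\cdot S_y+\sum_xh_x\cdot S_x\Big)\prod_xdS_x\ne0 .
\]
\end{prop}

By rotation invariance, the same holds in any orthonormal frame of $\R^N$. The proposition also implies that $p$ is differentiable for $h>0$.

Let $La(x)=\sum_yJ(x-y)(a(x)-a(y))$. Its multiplier satisfies $\widehat L(\xi)\asymp|\xi|^\alpha$ on $[-\pi,\pi]^d$, and $\widehat L(\xi)\sim c_\alpha|\xi|^\alpha$ as $\xi\to0$. Put
\[
(a,L^{-1}a)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}|\widehat a|^2/\widehat L .
\]
The measures $\mu_{K,h}$ are reflection positive with respect to coordinate hyperplanes through sites and through midpoints of bonds, and they satisfy Gaussian domination \cite{FILS}. In infinite volume this reads as follows.

\begin{prop}\label{p:GD}
For $a\in\ell^1(\Z^d)$ and $1\le j\le N$,
\begin{equation}\label{e:GD}
\mu\big(\exp u^j(a)\big)\le\exp\frac{(a,L^{-1}a)}{2\beta}.
\end{equation}
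\end{prop}

Indeed, \cite{FILS} gives this bound on the torus for functions with sum zero. Apply it to a finitely supported $a$ minus its average over the torus. Since $p$ is differentiable at $h>0$, the mean spin on the torus tends in probability to $p'(h)e$, and $p'(h)\to m$ as $h\downarrow0$. The extension to $\ell^1$ is by continuity.

It follows from \eqref{e:GD} that $\mu(u_x)=0$ and $1-m^2\le C(d,\alpha,N)/\beta$. In particular $m>0$ for all large $\beta$.

\section{Spin picture for the Rosenblatt process}

For $\psi\in\T$, $\varphi\in\T_c$ and $2\le k\le N$ define
\begin{equation}\label{e:fields}
\pr{X_n^k}\psi=n^{-(d+\alpha)/2}\sum_x\psi(x/n)S^k_x,\qquad
\pr{Y_n}\varphi=n^{-\alpha}\sum_x\varphi(x/n)(S^1_x-m).
\end{equation}
Let $X^2,\dots,X^N$ be independent copies of $X$.

\begin{prop}\label{p:trans}
Any finite family of the variables $\pr{X_n^k}\psi$ converges in law, and with all moments, to the corresponding family $\pr{X^k}\psi$.
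\end{prop}

Gaussian domination bounds longitudinal sums only by $n^{(d+\alpha)/2}$, which is much larger than $n^\alpha$. To do better we introduce the observation scheme.

Let $n$ be a large power of $2$ and $W=\{1,\dots,n\}^d$. For each power of two $r\le n$, let $\D_r$ be the partition of $W$ into cubes of side $r$. For $I\in\D_r$ put
\[
M_I=r^{-d}\sum_{x\in I}S_x,\qquad
\lambda_I=\lambda_r=\tfrac12\beta d^{-(d+\alpha)/2}\,r^{d-\alpha},\qquad
\eps_r=r^{(\alpha-d)/2}.
\]
Summing a geometric series over the cubes that contain two given points, we get
\begin{equation}\label{e:ferro}
\sum_{I\ni x,y}\lambda_I|I|^{-2}\le\beta J(x-y),\qquad x\ne y.
\end{equation}
Let $S$ have law $\mu$, and let $B_I$ be independent standard Brownian motions in $\R^N$, independent of $S$. We observe
\[
\eta_I(t)=t\lambda_IM_I+\lambda_I^{1/2}B_I(t),\qquad0\le t\le1.
\]

Let $r_0$ be the least power of $2$ above $(\log n)^{2/(d-\alpha)}$. A \emph{stage} is a pair $(r,t)$, where $r\in[r_0,n/2]$ is a power of $2$ and $t\in[0,1]$. At this stage we set $t_I=1$, $t$ or $0$, according as the side of $I$ is larger than, equal to, or smaller than $r$. Let $\F_{r,t}$ be generated by all $\eta_I(s)$ with $s\le t_I$. Note that $\F_{r,1}=\F_{r/2,0}$.

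For $v=(v_x)_{x\in W}$ with $v_x\in\R^N$, define the probability measure
\begin{equation}\label{e:nu}
\nu_v(dS)\ \propto\ \exp\Big(b\sum_{x\in W}(e+v_x)\cdot S_x-\frac12\sum_It_I\lambda_I|M_I|^2\Big)\,\mu(dS),
\qquad b=m\sum_{I\ni x}\frac{t_I\lambda_I}{|I|}.
\end{equation}
The number $b$ does not depend on $x\in W$. Since $m>0$, we have $b\asymp r^{-\alpha}$. By Bayes' formula, the conditional law of $S$ given $\F_{r,t}$ is $\nu_V$, where
\begin{equation}\label{e:V}
V_x=\frac1b\sum_{I\ni x}\frac{\lambda_I}{|I|}\Big(t_I(M_I-me)+\lambda_I^{-1/2}B_I(t_I)\Big).
\end{equation}
By \eqref{e:ferro}, $\nu_v$ is still ferromagnetic, but it now carries a field of strength about $r^{-\alpha}$ in $W$.

Write $\|v\|=\max_x|v_x|$, $\Phi_x(v)=\nu_v(S_x)$ and $\Phi_I(v)=\nu_v(M_I)$. For complex $v$ these are defined by the same ratios of integrals. Derivatives in $v$ are measured as multilinear maps with respect to the norm $\|\cdot\|$.

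\begin{lem}\label{l:an}
At every stage, $\Phi_x$ is holomorphic on $\{\|v\|<1/10\}$ for $x\in W$, and $\|D^j\Phi_x(v)\|\le C$ for $\|v\|\le1/40$ and $0\le j\le3$.
\end{lem}

The next lemma says that the first component of the magnetization hardly reacts to the field.

\begin{lem}\label{l:stiff}
Let $\sigma_n$ be the supremum of $\|D\Phi^1_I(0)\|$ over all stages $(r,t)$ and all $I\in\D_r$. Then $\sigma_n\to0$ as $n\to\infty$.
\end{lem}

These lemmas give the correct order of the longitudinal sums. They also show that such a sum is close to a quadratic function of finitely many transverse averages.

\begin{prop}\label{p:red}
Let $F=u^1(a)$, where $|a|\le\one_W$. The following hold uniformly in $a$.
\begin{itemize}
\item[(a)] If $\alpha>d/2$, then $\mu(F^2)\le Cn^{2\alpha}$. If $\alpha\le d/2$, then $\mu(F^2)\le C(\delta)n^{d+\delta}$ for every $\delta>0$.
\item[(b)] Let $\alpha>d/2$ and $\kappa\in\{1/2,1/4,\dots\}$. There are polynomials $q_n$ of degree at most $2$, with coefficients bounded by $C(\kappa)$, such that
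\[
\limsup_{n\to\infty}\Big\|n^{-\alpha}F-q_n\big((M^k_I/\eps_n)_{I\in\D_{\kappa n},\,k\ge2}\big)\Big\|_2^2\le C\kappa^{2\alpha-d}\log(1/\kappa).
\]
\end{itemize}
\end{prop}

We can now state the main result. Here $n$ again runs over all positive integers.

\begin{thm}\label{t:main}
Let $N\in\{2,3\}$ and $d/2<\alpha<\min(d,2)$, and let $\beta$ be any inverse temperature with $m>0$. Put
\[
Y=-\frac1{2m}\sum_{k=2}^N\wick{(X^k)^2}.
\]
Then any finite family of the variables $\pr{X^k_n}\psi$ and $\pr{Y_n}\varphi$, with $\psi\in\T$ and $\varphi\in\T_c$, converges in law, and with second moments, to the corresponding family $\pr{X^k}\psi$, $\pr Y\varphi$.
\end{thm}

For $d=1$ define
\[
B^k_n(t)=n^{-(1+\alpha)/2}\sum_{x=1}^{nt}S^k_x,\qquad\xi_n(t)=n^{-\alpha}\sum_{x=1}^{nt}(S^1_x-m)
\]
when $nt$ is an integer, and by linear interpolation otherwise.

\begin{thm}\label{t:ros}
Let $d=1$, $N\in\{2,3\}$, $1/2<\alpha<1$ and $m>0$. For every $\tau>0$,
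\[
(B^2_n,\dots,B^N_n,\xi_n)\Rightarrow\Big(K_1B^2,\dots,K_1B^N,\,-K_2\sum_{k=2}^N\xi^k\Big)\quad\text{in }C([0,\tau])^N.
\]
Here $(B^k,\xi^k)$ are independent copies of the pair $(B,\xi)$ in \eqref{e:pair}, and
\[
K_1=\Big(\frac{2\gamma}{\alpha(1+\alpha)}\Big)^{1/2},\qquad K_2=\frac{\gamma}{m\sqrt{2\alpha(2\alpha-1)}},\qquad\gamma=\frac{\alpha\tan(\pi\alpha/2)}{2\pi\beta}.
\]
In particular, for the XY chain the limit of $\xi_n$ is $-K_2$ times the Rosenblatt process with parameter $\alpha$.
\end{thm}

\section{Decay of correlations}

The dependence exponent of the Rosenblatt process with parameter $H$ is $2-2H$ \cite[Theorem 4.1]{BGT}. In the spin chain the same exponent is visible at the level of single spins.

\begin{thm}\label{t:corr}
Let $d=1$, $N\in\{2,3\}$, $0<\alpha<1$ and $m>0$. As $|x|\to\infty$,
\[
\mu(S^k_0S^k_x)\sim\gamma|x|^{\alpha-1},\qquad k\ge2.
\]
If moreover $\alpha>1/2$, then
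\[
\mu(S_0^1S^1_x)-m^2\sim\frac{N-1}{2m^2}\,\gamma^2|x|^{2\alpha-2}.
\]
\end{thm}

Thus the longitudinal correlation is asymptotic to $(N-1)/(2m^2)$ times the square of the transverse one. This is the relation predicted in \cite{PP}, with its constant.

\section{Additional comments}

\subsection{The Gaussian regime}

For $\alpha\le d/2$, Proposition \ref{p:red}(a) shows that the variance of the longitudinal sum is at most $n^{d+o(1)}$. One expects a central limit theorem in this range, with a logarithmic correction at $\alpha=d/2$. We do not prove it here.

\subsection{Other models}

The assumption $N\le3$ is used only through Proposition \ref{p:LY}. The long range couplings are needed in \eqref{e:ferro}, so the method does not cover nearest neighbor interactions.

\subsection{Hermite processes of higher order}

Let $f$ be a smooth local function of the XY chain, and let $\bar f(\vartheta)$ be its mean after all spins are rotated by the angle $\vartheta$. Let $q\ge1$ be the order of the first nonzero derivative of $\bar f$ at $0$. The functions $S^2_0$ and $S_0^1$ have $q=1$ and $q=2$. It is natural to conjecture that the centered partial sums of the translates of $f$ converge to the Hermite process of order $q$ whenever $q(1-\alpha)<1$.

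\section{Proofs}

We begin with some consequences of Gaussian domination. Splitting the integral at $|\xi|=1/r$ gives
\[
(a,L^{-1}a)\le C\big(r^{\alpha-d}\|a\|_{\ell^1}^2+r^\alpha\|a\|_{\ell^2}^2\big).
\]
Hence, if $|a|\le1$ and the support of $a$ has at most $r^d$ points, then $r^{-(d+\alpha)/2}u^j(a)$ has uniformly Gaussian tails by \eqref{e:GD}. In particular,
\begin{equation}\label{e:block}
\|u^j(a)\|_p\le C(p)\,r^{(d+\alpha)/2},\qquad p<\infty .
\end{equation}
Summing over cubes of side $n$, we see that \eqref{e:block} also holds with $r=n$ whenever
\[
|a(x)|\le\omega(x):=(1+|x|/n)^{-d-\alpha}.
\]

Next, for $\psi\in\T$,
\begin{equation}\label{e:star}
\limsup_{n\to\infty}\|\pr{X_n^k}\psi\|_p\le C(p)\|\psi\|_* .
\end{equation}
Indeed, with $\psi_n=\psi(\cdot/n)$,
\[
n^{-d-\alpha}(\psi_n,L^{-1}\psi_n)=(2\pi)^{-d}\int_{[-\pi n,\pi n]^d}\frac{|n^{-d}\widehat{\psi_n}(\xi/n)|^2}{n^\alpha\widehat L(\xi/n)}\,d\xi\ \longrightarrow\ \beta\|\psi\|_*^2 .
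\]
Here we use dominated convergence on $\{|\xi|\le R\}$. By Parseval's identity, the rest of the integral is at most $C(\psi)R^{-\alpha}$.

Finally, the functions $\LL g$, $g\in C_c^\infty$, are dense in $\T$ for the norm $\|\cdot\|_*$. To see this, note that an element of $L^2(|\xi|^{-\alpha}d\xi)$ orthogonal to every $|\xi|^\alpha\widehat g$ is a tempered distribution that annihilates every $\widehat g$. So it vanishes.

The next lemma is the Ward identity for a slowly varying rotation.

\begin{lem}\label{l:ward}
Fix $k\ge2$ and $g\in C_c^\infty(\R^d)$, and let
\[
\mathcal R_n=n^{-(d-\alpha)/2}\sum_xg(x/n)\Big(S^1_x\frac\partial{\partial S^k_x}-S^k_x\frac\partial{\partial S^1_x}\Big).
\]
There are random variables $\zeta_n$, tending to $0$ in every $L^p$, $p<\infty$, such that
\begin{equation}\label{e:ward}
\mu(\mathcal R_nF)=\beta m\,\mu\big(F\,(\pr{X^k_n}{\LL g}+\zeta_n)\big)
\end{equation}
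for every continuous $F$ with continuous derivatives in each spin.
\end{lem}

\pf{Lemma \ref{l:ward}} Put $g_n=g(\cdot/n)$ and $j_{xy}=S^k_xS^1_y-S^1_xS^k_y$. Integration by parts in the conditional law of each spin gives
\[
\mu(\mathcal R_nF)=\beta n^{-(d-\alpha)/2}\mu(F\mathcal J),\qquad\mathcal J=\sum_{x,y}J(x-y)g_n(x)j_{xy}.
\]
Fix $\delta\in(0,1)$ and a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Write $J=J^{\rm in}+J^{\rm out}$, where $J^{\rm out}(x)=J(x)\chi(|x|/(\delta n))$. Split $\mathcal J$ and $L$ accordingly. Constants in this proof may depend on $g$.

For the inner part we use the classical diamagnetic inequality, whose proof we recall. On the torus write $(S^1_x,S^k_x)=\rho_x(\cos\theta_x,\sin\theta_x)$. In the interaction, replace $\cos(\theta_x-\theta_y)$ by $\cos(\theta_x-\theta_y-\vartheta_{xy})$, with $\vartheta$ antisymmetric. Before this change, every factor of the density has nonnegative Fourier coefficients in the angles. The change only multiplies these coefficients by phases, so it cannot increase the partition function.

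Take $\vartheta_{xy}=\arcsin A_{xy}$, where $A$ is antisymmetric, finitely supported, and $|A|\le1$. Since $1-\cos\vartheta_{xy}\le A_{xy}^2$, we obtain in the limit
\begin{equation}\label{e:dia}
\mu\Big(\exp\Big[\beta\sum_{\{x,y\}}J(x-y)A_{xy}j_{xy}\Big]\Big)\le\exp\Big[\beta\sum_{\{x,y\}}J(x-y)A_{xy}^2\Big].
\end{equation}
By antisymmetry, $\mathcal J^{\rm in}=\sum_{\{x,y\}}J^{\rm in}(x-y)(g_n(x)-g_n(y))j_{xy}$. Moreover,
\[
\sum_{|x-y|\le2\delta n}J(x-y)(g_n(x)-g_n(y))^2\le C\delta^{2-\alpha}n^{d-\alpha}.
\]
For large $n$ we can therefore apply \eqref{e:dia} with
\[
A_{xy}=\pm(\delta^{2-\alpha}n^{d-\alpha})^{-1/2}\,(g_n(x)-g_n(y))\,\big(1-\chi(|x-y|/(\delta n))\big).
\]
This gives
\begin{equation}\label{e:in}
\limsup_{n\to\infty}n^{-(d-\alpha)/2}\|\mathcal J^{\rm in}\|_p\le C(p)\delta^{1-\alpha/2}.
\end{equation}

For the outer part, put $a^y(x)=J^{\rm out}(x-y)g_n(x)$. Substituting $S=me+u$, we get
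\begin{equation}\label{e:out}
\mathcal J^{\rm out}=m\,u^k(L^{\rm out}g_n)+\sum_y\big[u^1_y\,u^k(a^y)-u^k_y\,u^1(a^y)\big].
\end{equation}
The functions $a^y$ are supported in the support of $g_n$. For $|y-y'|\le n$,
\[
|a^y|\le C(\delta)n^{-d-\alpha}\omega(y),\qquad|a^y-a^{y'}|\le C(\delta)n^{-d-\alpha}\omega(y)\,|y-y'|/n .
\]
Partition $\Z^d$ into cubes of side $\ell=\lfloor\sqrt n\rfloor$. In the last sum of \eqref{e:out}, replace $a^y$ by $a^{y'}$, where $y'$ is a fixed point of the cube containing $y$. We have $|u_y|\le2$ and $\sum_y\omega(y)\le Cn^d$, so by \eqref{e:block} the error has $L^p$ norm at most $C(\delta,p)n^{(d-\alpha)/2}\ell/n$. After the replacement, apply \eqref{e:block} also to the sum of $u_y$ over each cube. This bounds what remains by $C(\delta,p)n^{(d-\alpha)/2}\ell^{(\alpha-d)/2}$. Hence the last sum of \eqref{e:out} is $o(n^{(d-\alpha)/2})$ in $L^p$.

Lastly, $n^\alpha L^{\rm out}g_n(x)$ is a Riemann sum, and uniformly in $x$,
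\[
|n^\alpha L^{\rm out}g_n(x)-\LL g(x/n)|\le(C\delta^{2-\alpha}+o(1))\,\omega(x).
\]
Together with \eqref{e:block} and \eqref{e:in}, this yields
\[
\limsup_{n\to\infty}\big\|n^{-(d-\alpha)/2}\mathcal J-m\pr{X^k_n}{\LL g}\big\|_p\le C(p)\delta^{1-\alpha/2}.
\]
The left side does not depend on $\delta$, so it is zero. \qed

\medskip
We record how $\mathcal R_n$ acts on the fields \eqref{e:fields}. By \eqref{e:block},
\begin{equation}\label{e:act}
\mathcal R_n\pr{X^l_n}\psi\to\delta_{kl}\,m\int g\psi\quad\text{in every }L^p,\ p<\infty,\qquad
\mathcal R_n\pr{Y_n}\varphi=-\pr{X^k_n}{g\varphi}.
\end{equation}

\pf{Proposition \ref{p:trans}} Let $g_2,\dots,g_N\in C_c^\infty$, and put
\[
U_n=\sum_k\pr{X^k_n}{\LL g_k},\qquad f_n(t)=\mu(\exp(itU_n)).
\]
Apply \eqref{e:ward} to $F=\exp(itU_n)$ with $g=g_k$, and sum over $k$. By \eqref{e:act},
\[
f_n'(t)=-ts^2f_n(t)+o(1),\qquad s^2=\beta^{-1}\sum_k\int g_k\LL g_k=\sum_k\|\LL g_k\|_*^2,
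\]
locally uniformly in $t$. So $U_n$ converges in law to a centered Gaussian variable with variance $s^2$. By \eqref{e:star} and density, we may replace the functions $\LL g_k$ by arbitrary elements of $\T$. The Cram\'er--Wold device gives joint convergence, and \eqref{e:star} gives convergence of moments. \qed

\pf{Lemma \ref{l:an}} First replace $\mu$ in \eqref{e:nu} by $\mu_{K,h}$, with $h>0$ and $K$ large. By \eqref{e:ferro} and $J_K\ge J$, the resulting couplings are nonnegative. The field is $he+b(e+v_x)$ in $W$ and $he$ elsewhere.

Let $e'$ be a real unit vector with $|e'-e|\le1/10$, and let $\|v\|<1/10$. Both $e$ and $e+v_x$ are within distance $1/5$ of $e'$. So all the fields satisfy the hypothesis of Proposition \ref{p:LY} in a frame with first vector $e'$. In particular the partition function $Z(v)$ is not zero.

We claim that
\begin{equation}\label{e:herg}
\re\,(e'\cdot\Phi_x(v))\ge0 .
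\end{equation}
Add one new spin $S'$, coupled only to $S_x$, with coupling $\epsilon$ and field $se'$. The new partition function is entire in $(\epsilon,s)$. It equals
\[
Z(v)\big[z(s)+\epsilon\,(e'\cdot\Phi_x(v))\,z'(s)+O(\epsilon^2)\big],\qquad z(s)=\int\exp(s\,e'\cdot S')\,dS'.
\]
Here $z(s)$ is the Bessel function $I_0(s)$ for $N=2$, and $\sinh(s)/s$ for $N=3$. In both cases $z$ has a simple zero $s_0$ on the imaginary axis. By the implicit function theorem, the new partition function vanishes at a point
\[
s(\epsilon)=s_0-\epsilon\,e'\cdot\Phi_x(v)+O(\epsilon^2).
\]
Proposition \ref{p:LY} forces $\re s(\epsilon)\le0$ for small $\epsilon>0$. This proves \eqref{e:herg}.

The number $e'\cdot\Phi_x(0)$ is real and at most $1$. Apply Carath\'eodory's inequality for functions with nonnegative real part on each complex line through $0$. It gives $|e'\cdot\Phi_x(v)|\le3$ for $\|v\|\le1/20$. Using $N$ fixed linearly independent vectors $e'$, we get $|\Phi_x(v)|\le C$ on this set.

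Now pass to the limit defining $\mu$. The integrals in \eqref{e:nu} converge locally uniformly in $v$, and the limiting normalization is positive at $v=0$. By Hurwitz's theorem it has no zero in $\{\|v\|<1/10\}$. So the bound on $\Phi_x$ persists, and Cauchy's estimates bound the derivatives. \qed

\medskip
We need two more facts about the scheme. First, for real $v$ and $z$, and bounded $F$,
\begin{equation}\label{e:der}
D\big(\nu_v(F)\big)[z]=b\,\Cov_v\Big(F,\sum_{y\in W}z_y\cdot S_y\Big),
\end{equation}
where $\Cov_v$ denotes covariance under $\n�u_v$.

Second, $V$ is constant on each cube of $\D_r$. In \eqref{e:V}, the term coming from a cube of side $r'\ge r$ has Gaussian tails on the scale $(r/r')^\alpha\eps_{r'}$. So $V_x$ has Gaussian tails on the scale $\eps_r$, and
\begin{equation}\label{e:tail}
P(\|V\|>s)\le C(n/r)^d\exp(-cs^2/\eps_r^2),\qquad
(E\|V\|^p)^{1/p}\le C(p)\,\eps_r\sqrt{\log(2n/r)} .
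\end{equation}
Since $\eps_r^{-2}\ge(\log n)^2$, we have $E\|V\|\to0$. For fixed $s>0$ and large $n$ we also have $P(\|V\|>s)\le n^{-4d}$. Both statements are uniform over the stages.

\pf{Lemma \ref{l:stiff}} Let $v$ be real with $\|v\|\le1/40$, and let $I\in\D_r$. Under $\nu_v$, condition on the spins outside $I$. Compare the resulting Hamiltonian with the one in $I$ with free boundary conditions and zero field. The difference consists of three parts:
\begin{itemize}
\item the interaction across the boundary of $I$, which is $o(r^d)$ because $J$ is summable;
\item the field term, which is at most $Cbr^d\le Cr^{d-\alpha}$;
\item the quadratic terms in \eqref{e:nu}, whose oscillation in the spins of $I$ is at most $C\sum_{I'\supset I}\lambda_{I'}r^d/|I'|\le Cr^{d-\alpha}$.
\end{itemize}
Hence, for each fixed $h>0$, Jensen's inequality gives
\[
hr^d\,\Phi^1_I(v)\le\log\nu_v\big(\exp(hr^dM^1_I)\big)\le r^d\big(p(h)-p(0)+o(1)\big)
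\]
as $r\to\infty$. We have $r\ge r_0\to\infty$ and $(p(h)-p(0))/h\to m$ as $h\downarrow0$. Therefore $\Phi^1_I(v)\le m+o(1)$ as $n\to\infty$, uniformly in the stage, $I$ and $v$.

On the other hand, $E\Phi^1_I(V)=\mu(M_I^1)=m$. The bound $|\Phi_I(v)-\Phi_I(0)|\le C\|v\|$ holds for all real $v$, by Lemma \ref{l:an} and $|\Phi_I|\le1$. So $\Phi_I^1(0)=m+o(1)$.

Thus $0$ is almost a maximum point of $\Phi_I^1$ on the real ball. For real $z$ with $\|z\|\le1$ and $0<s\le1/40$, Taylor's formula and Lemma \ref{l:an} give
\[
s\,D\Phi^1_I(0)[z]\le\Phi_I^1(sz)-\Phi_I^1(0)+Cs^2\le o(1)+Cs^2 .
\]
Apply this to $\pm z$, and note that the norm for complex $z$ is at most twice the norm for real $z$. We get $\limsup\sigma_n\le Cs$, and $s$ is arbitrary. \qed

\pf{Proposition \ref{p:red}} Let $w(r,t)=E\Var(F\mid\F_{r,t})$. We first bound $w$, and then study $E(F\mid\F_{r,t})$ when $r$ is comparable to $n$.

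\smallskip
\emph{Step 1: one scale.} By It\^o's formula applied to \eqref{e:nu}, the martingale $t\mapsto E(F\mid\F_{r,t})$ has quadratic variation $\lambda_r\sum_{I\in\D_r}|\Cov_V(F,M_I)|^2dt$. This is the usual filtering equation. Hence
\begin{equation}\label{e:ito}
-\frac{\partial w}{\partial t}(r,t)=\lambda_r\sum_{I\in\D_r}\sum_{j=1}^NE\big[\Cov_V(F,M^j_I)^2\big].
\end{equation}
Let $A=\{\|V\|\le s\}$, with $s\le1/40$ to be chosen. The complement of $A$ contributes at most $Cn^{3d}P(A^c)\le C$ to \eqref{e:ito}, for large $n$.

Consider the terms with $j=1$. In \eqref{e:der} take $F=M_I^1$, and let $z$ equal $\pm e$ on each cube of $\D_r$. Since $br^d\asymp\lambda_r$, Lemmas \ref{l:an} and \ref{l:stiff} give, on $A$,
\[
\lambda_r\sum_{I'\in\D_r}|\Cov_V(M^1_I,M^1_{I'})|\le C\|D\Phi^1_I(V)\|\le C(\sigma_n+s).
\]
So the symmetric matrix $(\lambda_r\Cov_V(M^1_I,M^1_{I'}))$ has operator norm at most $C(\sigma_n+s)$. Apply the Cauchy--Schwarz inequality to $F$ and $\sum_I\Cov_V(F,M_I^1)M_I^1$. It gives, on $A$,
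\begin{equation}\label{e:long}
\lambda_r\sum_{I\in\D_r}\Cov_V(F,M^1_I)^2\le C(\sigma_n+s)\Var(F\mid\F_{r,t}).
\end{equation}

Now let $j\ge2$. By \eqref{e:der}, $\Cov_v(F,M^j_I)=b^{-1}D\Phi^j_I(v)[ae]$. This vanishes at $v=0$, because $\nu_0$ is invariant under $S^j\mapsto-S^j$. By Lemma \ref{l:an}, on $A$,
\begin{equation}\label{e:tr}
|\Cov_V(F,M^j_I)|\le Cr^\alpha\|V\| .
\end{equation}
By \eqref{e:tail}, these terms contribute to \eqref{e:ito} at most
\[
C\lambda_r(n/r)^dr^{2\alpha}\eps_r^2\log(2n/r)\le Cn^dr^{2\alpha-d}\log(2n/r).
\]

Given $\delta\in(0,1)$, choose $s$ so that the constant in \eqref{e:long} is at most $\delta\log2$ for large $n$. Gronwall's lemma then gives, for $n\ge n(\delta)$,
\begin{equation}\label{e:rec}
w(r,0)\le2^\delta\big(w(r,1)+Cn^dr^{2\alpha-d}\log(2n/r)\big).
\end{equation}

\smallskip
\emph{Step 2: all scales.} At the stage $(r_0,1)$, \eqref{e:der} and Lemma \ref{l:an} give, on $A$,
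\[
\Var(F\mid\F_{r_0,1})=b^{-1}\sum_xa(x)D\Phi^1_x(V)[ae]\le Cn^dr_0^\alpha .
\]
Thus $w(r_0,1)\le Cn^dr_0^\alpha$. Since $w(r,1)=w(r/2,0)$, iterating \eqref{e:rec} yields
\begin{equation}\label{e:w}
w(r,0)\le Cn^d\Big(n^\delta r_0^\alpha+\sum_{r_0\le r'\le r}(r/r')^\delta\,(r')^{2\alpha-d}\log(2n/r')\Big),
\end{equation}
where $r'$ runs over powers of $2$. If $\alpha\le d/2$, this shows that $w(n/2,0)\le n^{d+o(1)}$. If $\alpha>d/2$, take $\delta=(2\alpha-d)/2$. The sum is then dominated by its last term, and
\begin{equation}\label{e:wk}
\limsup_{n\to\infty}n^{-2\alpha}w(\kappa n,0)\le C\kappa^{2\alpha-d}\log(1/\kappa).
\end{equation}

\smallskip
\emph{Step 3: the largest scales.} Fix $\kappa$ and consider the stage $(\kappa n,0)$. In this step constants may depend on $\kappa$. Write $w=w(\kappa n,0)$ and $\eps=\eps_n$, so that $n^d\eps^2=n^\alpha$. By \eqref{e:tail}, $E\|V\|^p\le C(p)\eps^p$.

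Let $\Psi(v)=\nu_v(F)$, regarded as a function of the values of $v$ on the $\kappa^{-d}$ cubes of $\D_{\kappa n}$. Then $E(F\mid\F_{\kappa n,0})=\Psi(V)$. By Lemma \ref{l:an} and the trivial bound $|\Psi|\le2n^d$, for all real $v$,
\begin{equation}\label{e:tay}
\Psi(v)=\Psi(0)+D\Psi(0)[v]+\tfrac12D^2\Psi(0)[v,v]+O(n^d\|v\|^3),\qquad\|D^2\Psi(0)\|\le Cn^d .
\end{equation}

We need a better bound on the linear term. Let $z\in\R^N$ be a unit vector and $I\in\D_{\kappa n}$. By \eqref{e:der}, the Cauchy--Schwarz inequality and \eqref{e:block},
\[
E\big|D\Psi(V)[z\one_I]\big|=b|I|\,E|\Cov_V(F,z\cdot M_I)|\le Cn^{d-\alpha}w^{1/2}\eps .
\]
On the event $\{\|V\|\le1/40\}$, whose probability tends to $1$, we have $\|D\Psi(V)-D\Psi(0)\|\le Cn^d\|V\|$. Hence
\begin{equation}\label{e:lin}
\eps\,\|D\Psi(0)\|\le C(w^{1/2}+n^\alpha).
\end{equation}
From \eqref{e:tay} and \eqref{e:lin} we get $\Var\Psi(V)\le C(w+n^{2\alpha})$. Since $\mu(F^2)=w+\Var\Psi(V)$, the choice $\kappa=1/2$ and Step 2 prove (a).

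Now let $\alpha>d/2$. By \eqref{e:wk}, \eqref{e:tay} and \eqref{e:lin}, $n^{-\alpha}\Psi(V)$ differs by $O(\eps)$ in $L^2$ from a polynomial of degree at most $2$ in $V/\eps$ with bounded coefficients. The constant term is bounded because $E\Psi(V)=0$. So the squared $L^2$ distance from $n^{-\alpha}F$ to this polynomial obeys the bound in \eqref{e:wk}.

Take the conditional expectation of the polynomial given $S$. This does not increase its distance from $n^{-\alpha}F$. By \eqref{e:V}, $V/\eps$ is a linear function, with bounded coefficients, of the vectors $(M_I-me)/\eps$, $I\in\D_{\kappa n}$, plus an independent Gaussian vector with bounded covariance. So we obtain a polynomial of degree at most $2$ in the vectors $(M_I-me)/\eps$, again with bounded coefficients.

By (a), $\|(M^1_I-m)/\eps\|_2\le C\eps$. By \eqref{e:block} and interpolation, $(M^1_I-m)/\eps$ tends to $0$ in every $L^p$, $p<\infty$. Setting these variables equal to zero gives $q_n$ and proves (b). \qed

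\pf{Theorem \ref{t:main}} Fix $\varphi\in\T_c$, and write $Q_n=\pr{Y_n}\varphi$ and $Q=\pr Y\varphi$. By Proposition \ref{p:red}(a) and translation invariance, $Q_n$ is bounded in $L^2$. We write $q(X)$ for a polynomial of degree at most $2$ in finitely many variables $\pr{X^k}\psi$, and $q(X_n)$ for the same polynomial in the variables $\pr{X^k_n}\psi$.

\smallskip
\emph{Step 1: mixed moments.} We show that for every such $q$,
\begin{equation}\label{e:mix}
\mu\big(Q_n\,q(X_n)\big)\to E\big(Q\,q(X)\big).
\end{equation}
For constants and linear monomials both sides vanish, by centering and reflection symmetry.

Apply \eqref{e:ward} to $F=Q_n\pr{X^l_n}\psi$. This is bounded in $L^{3/2}$, so the term containing $\zeta_n$ tends to $0$. By \eqref{e:act}, $\mu(Q_n)=0$ and Proposition \ref{p:trans},
\[
\beta m\,\mu\big(Q_n\pr{X^k_n}{\LL g}\pr{X^l_n}\psi\big)
=-\mu\big(\pr{X^k_n}{g\varphi}\pr{X^l_n}\psi\big)+o(1)\ \longrightarrow\ -\delta_{kl}\int\varphi\,g\,(G*\psi).
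\]
By \eqref{e:wick} and $G*\LL g=g/\beta$, the limit equals $\beta m\,E\big(Q\pr{X^k}{\LL g}\pr{X^l}\psi\big)$. By \eqref{e:star}, H\"older's inequality and density, we may replace $\LL g$ by any element of $\T$. This proves \eqref{e:mix}.

\smallskip
\emph{Step 2: the norm.} We show that
\begin{equation}\label{e:norm}
\limsup_{n\to\infty}\|Q_n\|_2\le\|Q\|_2 .
\end{equation}
Fix $\delta>0$ and a subsequence along which $\|Q_n\|_2$ tends to its upper limit. Enclose the support of $\varphi(\cdot/n)$ in a cube whose side $n'$ is a power of $2$ comparable to $n$. Apply Proposition \ref{p:red}(b) in this cube, with a small $\kappa$.

Along a further subsequence, the ratio $n'/n$, the coefficients of $q_{n'}$, and the $\kappa^{-d}$ subcubes rescaled by $1/n$ all converge. By \eqref{e:block} we may replace these subcubes by their limits. We obtain a fixed $q$ such that, along the subsequence,
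\[
\limsup\|Q_n-q(X_n)\|_2\le\delta .
\]
For any other polynomial $q'$ of the same type, \eqref{e:mix} and Proposition \ref{p:trans} give
\[
\big|E\big((Q-q(X))\,q'(X)\big)\big|=\lim\big|\mu\big((Q_n-q(X_n))\,q'(X_n)\big)\big|\le\delta\,\|q'(X)\|_2 .
\]
The variables $q'(X)$ are dense in the sum of the Wiener chaoses of orders $0$, $1$ and $2$, and this sum contains $Q-q(X)$. Hence $\|Q-q(X)\|_2\le\delta$. It follows that
\[
\lim\|Q_n\|_2\le\delta+\|q(X)\|_2\le2\delta+\|Q\|_2,
\]
which proves \eqref{e:norm}.

\smallskip
\emph{Step 3: conclusion.} Expanding the square and using \eqref{e:mix} and \eqref{e:norm}, we get for every $q$
\[
\limsup_{n\to\infty}\|Q_n-q(X_n)\|_2\le\|Q-q(X)\|_2 .
\]
The right side can be made arbitrarily small. Do this for each of the finitely many test functions $\varphi$. The joint convergence in law and the convergence of second moments then follow from Proposition \ref{p:trans}. \qed

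\pf{Theorem \ref{t:ros}} The finite-dimensional distributions converge by Theorem \ref{t:main} and \eqref{e:pair}. By \eqref{e:block}, Proposition \ref{p:red}(a) and translation invariance,
\[
\mu\big((B^k_n(t)-B^k_n(s))^2\big)\le C|t-s|^{1+\alpha},\qquad\mu\big((\xi_n(t)-\xi_n(s))^2\big)\le C|t-s|^{2\alpha}
\]
for $|t-s|\ge1/n$. For smaller increments the same bounds follow from the linear interpolation. Both exponents exceed $1$, so Kolmogorov's criterion gives tightness. \qed

\pf{Theorem \ref{t:corr}} Fix $j$ and let $R(x)=\mu(u^j_0u^j_x)$. Reflection positivity through sites and through bonds shows that the matrices $(R(x+y))_{x,y\ge0}$ and $(R(x+y+1))_{x,y\ge0}$ are positive semidefinite. So $(R(x))_{x\ge0}$ is the moment sequence of a measure on $[0,\infty)$. Since $R$ is bounded, this measure is carried by $[0,1]$. Hence $R$ is nonnegative and nonincreasing for $x\ge0$.

The variance $\Sigma(n)$ of $u^j_1+\dots+u^j_n$ satisfies
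\[
\Sigma(n+1)-2\Sigma(n)+\Sigma(n-1)=2R(n).
\]
Suppose that $\Sigma(n)\sim An^{2H}$ with $1/2<H<1$. Two applications of the monotone density theorem \cite[Theorem 1.7.2]{BGoT} give
\[
R(x)\sim AH(2H-1)x^{2H-2}.
\]
For $j\ge2$, Proposition \ref{p:trans} gives $H=(1+\alpha)/2$ and $A=2\gamma/(\alpha(1+\alpha))$. For $j=1$ and $\alpha>1/2$, Theorem \ref{t:main} gives $H=\alpha$ and $A=(N-1)\gamma^2/(2m^2\alpha(2\alpha-1))$. Substituting these values proves the theorem. \qed

\begin{thebibliography}{99}\small
\bibitem{BO} T. Balaban, M. O'Carroll, Low temperature properties for correlation functions in classical $N$-vector spin models, Comm. Math. Phys. 199 (1999), 493--520.
\bibitem{BBD} R. Bauerschmidt, T. Bodineau, B. Dagallier, Stochastic dynamics and the Polchinski equation: an introduction, Probab. Surv. 21 (2024), 200--290.
\bibitem{BGoT} N. H. Bingham, C. M. Goldie, J. L. Teugels, Regular Variation, Cambridge University Press, 1987.
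\bibitem{BM} P. M. Bleher, P. Major, The large-scale limit of Dyson's hierarchical vector-valued model at low temperatures. The non-Gaussian case, Parts I and II, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 49 (1988), 7--85 and 87--143.
\bibitem{BGT} T. Bojdecki, L. G. Gorostiza, A. Talarczyk, From intersection local time to the Rosenblatt process, J. Theoret. Probab. 28 (2015), 1227--1249; arXiv:1307.6159.
\bibitem{BFLLS} J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, E. H. Lieb, T. Spencer, Lattice systems with a continuous symmetry III, Comm. Math. Phys. 78 (1981), 545--566.
\bibitem{DW} P. Dario, W. Wu, Massless phases for the Villain model in $d\ge3$, arXiv:2002.02946.
\bibitem{D} R. L. Dobrushin, Gaussian and their subordinated self-similar random generalized fields, Ann. Probab. 7 (1979), 1--28.
\bibitem{DM} R. L. Dobrushin, P. Major, Non-central limit theorems for non-linear functionals of Gaussian fields, Z. Wahrsch. Verw. Gebiete 50 (1979), 27--52.
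\bibitem{Du} F. Dunlop, Analyticity of the pressure for Heisenberg and plane rotator models, Comm. Math. Phys. 69 (1979), 81--88.
\bibitem{DN} F. Dunlop, C. M. Newman, Multicomponent field theories and classical rotators, Comm. Math. Phys. 44 (1975), 223--235.
\bibitem{E} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013), 532--569.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon, Phase transitions and reflection positivity I. General theory and long range lattice models, Comm. Math. Phys. 62 (1978), 1--34.
\bibitem{FR} J. Fr\"ohlich, P.-F. Rodriguez, Some applications of the Lee--Yang theorem, J. Math. Phys. 53 (2012), 095218.
\bibitem{GO} A. Giuliani, S. Ott, Low temperature asymptotic expansion for classical $O(N)$ vector models, arXiv:2302.07299.
\bibitem{LS} E. H. Lieb, A. D. Sokal, A general Lee--Yang theorem for one-component and multicomponent ferromagnets, Comm. Math. Phys. 80 (1981), 153--179.
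\bibitem{PP} A. Z. Patashinskii, V. L. Pokrovskii, Longitudinal susceptibility and correlations in degenerate systems, Soviet Phys. JETP 37 (1973), 733--736.
\bibitem{SF} M. Suzuki, M. E. Fisher, Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models, J. Math. Phys. 12 (1971), 235--246.
\bibitem{T} M. S. Taqqu, Weak convergence to fractional Brownian motion and to the Rosenblatt process, Z. Wahrsch. Verw. Gebiete 31 (1975), 287--302.
\bibitem{Tr} {\L}. Treszczotko, Particle picture representation of the non-symmetric Rosenblatt process and Hermite processes of any order, arXiv:1703.00781.
\end{thebibliography}

\end{document}
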